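\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tV}{\widetilde V}
\newcommand{\hV}{\widehat V}
\newcommand{\hd}{\hat\delta}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Dispersion surfaces determine the potential]{Honeycomb and centrosymmetric potentials\\ are determined by their dispersion surfaces}
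\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Floquet--Bloch spectrum, inverse spectral problem, honeycomb lattice, Bloch variety, exceptional point}

\begin{abstract}
We consider the inverse band structure problem for $-\Delta+V$ on $\R^d$, $d\ge2$, with $V$ bounded, periodic and centrosymmetric. We prove that two such potentials with the same Floquet--Bloch spectra are translates of each other, unless they split off, in orthogonal variables, a finite sum of one-dimensional potentials. No genericity, smallness or smoothness is assumed. Outside that class, this settles the isospectral problem of Eskin, Ralston and Trubowitz among centrosymmetric potentials. Two consequences are: (a) a honeycomb array of atomic wells, of any depth, is determined among honeycomb potentials by an arbitrarily small piece of one dispersion surface, for instance of its Dirac cone; (b) on a torus with simple length spectrum, the periodic eigenvalues alone determine an even analytic potential outside the excluded class, among even analytic potentials. The proof follows the exceptional points of the complex Bloch variety around closed loops.
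\end{abstract}

\maketitle

\section{Introduction}

This article asks how much of a crystal can be read from its dispersion surfaces. For crystals with a center of inversion, a class containing all honeycomb lattice potentials, we show that the answer is: everything, apart from an explicit family of exceptions built from finitely many functions of one variable.

\subsection{What the tight-binding limit forgets}

Fefferman, Lee-Thorp and Weinstein \cite{FLW} studied $-\Delta+\lambda^2V$, where $V$ is a sum of copies of an atomic well $V_0$ placed at the vertices of a honeycomb. They proved that, as $\lambda\to\infty$, the two lowest band functions satisfy
\begin{equation}\label{wallace}
\big(E^\lambda_\pm(k)-E_D^\lambda\big)/\rho_\lambda\ \longrightarrow\ \pm\big|1+e^{ik\cdot v_1}+e^{ik\cdot v_2}\big| .
\end{equation}
Here $E^\lambda_D$ is the Dirac energy, $\rho_\lambda>0$ is a hopping coefficient, and $v_1,v_2$ generate the period lattice. The limit is Wallace's dispersion relation. It does not depend on $V_0$, and the error is exponentially small in $\lambda$. One may therefore wonder whether different wells can produce exactly the same surface at finite $\lambda$. We shall see that they cannot.

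\subsection{The isospectral problem}

In one dimension a periodic potential is far from determined by its bands. Even potentials are no exception: each open gap carries a sign, and the signs can be changed independently without moving the bands \cite{MO,GT}.

Eskin, Ralston and Trubowitz \cite{ERT} began the study of the case $d\ge2$, where rigidity is expected unless variables separate; see \cite[Section 5]{Ku}. They showed that the Floquet spectra of $V$ determine those of its \emph{directional potentials}, obtained by keeping the Fourier modes on one line. Using further spectral invariants they obtained rigidity results for certain analytic potentials in the plane. Waters \cite{Wa} extended these to a dense class of analytic potentials, under conditions on the lattice. Veliev \cite{Ve} reconstructed dense classes of potentials in three dimensions, Gordon and Kappeler \cite{GK} studied separable potentials, and Eskin \cite{Es} excluded isospectral deformations of generic even analytic electric and magnetic potentials. For an arbitrary even potential, the directional spectra leave one undetermined sign for each open gap in each direction, and so in general a Cantor set of candidates; compare \cite{ER}.

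\subsection{Summary of results}

We address the following

\smallskip\noindent{\bf Problem:} Describe all centrosymmetric periodic potentials which have the same dispersion surfaces as a given one.

\smallskip\noindent{\bf The Main Theorem, Theorem \ref{main}:} Let $V$ and $\tV$ be bounded, real, even and periodic on $\R^d$, $d\ge2$, with the same dispersion surfaces. Suppose that $V$ is not of the form $V_1(x')+V_2(x'')$, with $x',x''$ orthogonal groups of variables ($x''$ possibly absent) and $V_1$ a nonconstant finite sum of one-dimensional potentials. Then $\tV$ is a translate of $V$.

\smallskip
The hypothesis holds for every crystal made of disjoint wells. In the plane it holds unless $V$ is a finite sum of one-dimensional potentials. The theorem has the following consequences.
\begin{enumerate}
\item[(A)] \emph{Corollaries \ref{piece} and \ref{honey}.} In the plane, any open piece of any one dispersion surface suffices, even if the origin and the unit of energy are unknown. In particular, for every $\lambda>0$ the left side of \eqref{wallace}, on any open set, determines $\lambda^2V_0$.
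\item[(B)] \emph{Corollary \ref{periodic}.} For even analytic potentials on a torus with simple length spectrum, the periodic eigenvalues alone suffice.
\end{enumerate}
We do not settle the whole problem of \cite{ERT}. Both potentials are assumed centrosymmetric, and finite sums of one-dimensional potentials are left aside; see Section \ref{remarks}.

\subsection{Outline}

Section \ref{floquet} sets up the Floquet--Bloch theory, and Section \ref{results} states the results and proves the corollaries. Section \ref{hill} interprets the sign of a Hill gap as a monodromy. Comparing $V$ with $\tV$ then gives a relative sign $\eps(n)=\pm1$ for each dual lattice vector $n$ labelling an open gap. The theorem amounts to saying that $\eps$ is a character.

For even potentials the Bloch Hamiltonian is complex symmetric. Where two plane waves, with momenta differing by $m$, are resonant at complex quasi-momentum, the eigenvalues collide along two hypersurfaces of exceptional points. The eigenvector is close to $(1,i)$ on one and to $(1,-i)$ on the other. The hypersurfaces are determined by the spectrum, but their labels are not. This gives a second relative sign $\eta(m)$ (Sections \ref{twolevel} and \ref{bragg}). In Section \ref{passage} we carry an exceptional point through the gap $n$ and find $\eta(m-n)=\eta(m)\eps(n)$. In Section \ref{completion} we apply this around closed polygons. We never need a lower bound on the coupling of two plane waves, only that it does not vanish identically. This is why no genericity is required.

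Several ingredients are borrowed. The picture of the Bloch variety at infinity, made of free sheets, Hill curves and handles, is due to Kn\"orrer and Trubowitz \cite{KT}; see also \cite{FKT}. The chirality of exceptional points of complex symmetric matrices is discussed in \cite{HH}. That three-wave interactions detect the sign of a product of Fourier coefficients is classical in electron diffraction \cite{GH}.

\subsection{Notations and conventions}

The period lattice is $\Lambda\subset\R^d$, $d\ge2$. Its dual is $\Gamma$, and $V(x)=\sum_{u\in\Gamma}\hV(u)e^{iu\cdot x}$. All potentials are real, bounded and even; a center of inversion can always be moved to the origin. The products $k\cdot u$, $k^2$ and $\psi^T\psi'$ are bilinear. The standard basis vectors of $\ell^2$ are written $\one_u$. A \emph{lattice plane} is a plane spanned by vectors of $\Gamma$. Two vectors are \emph{oblique} if they are neither parallel nor orthogonal. For $\delta\ne0$ we put $\hd=\delta/|\delta|$.

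\section{Floquet--Bloch theory and directional potentials}\label{floquet}

For $k\in\C^d$ the Bloch Hamiltonian acts on $\ell^2(\Gamma)$ by the matrix
\[
H(k)_{uu'}=(k+u)^2\delta_{uu'}+\hV(u-u').
\]
It has compact resolvent. The potential part, also denoted $\hV$, is real symmetric with norm $\|V\|_\infty$. Hence
\begin{equation}\label{sym}
H(k)^T=H(k),\qquad \overline{H(k)}=H(\bar k).
\end{equation}
For real $k$ the eigenvalues are $E_1(k)\le E_2(k)\le\cdots$. The \emph{Bloch variety} $B(V)=\{(k,E):E\in\spec H(k)\}$ is an analytic hypersurface in $\C^{d+1}$ \cite{Ku}. Objects attached to $\tV$ carry a tilde.

\begin{lemma}\label{realcomplex}
If $E_b(k)=\widetilde E_b(k)$ for all $b$ and all real $k$, then $B(V)=B(\tV)$.
\end{lemma}

\begin{proof}
Fix an integer $N>d/2$ and a ball in $\C^d$ centered at $0$. For large $z>0$, $\operatorname{Tr}(H(k)+z)^{-N}$ is holomorphic on the ball. It is the same for both potentials when $k$ is real, and hence for all $k$. By Lidskii's theorem it equals $\sum(E+z)^{-N}$, summed over the eigenvalues. This is a meromorphic function of $z$ whose poles are the points $-E$.
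\end{proof}

For primitive $\delta\in\Gamma$ the \emph{directional potential} is
\[
q_\delta(t)=\sum_{j\in\Z}\hV(j\delta)e^{ij|\delta|t}.
\]
It is an average of $V$, so it is real, even and bounded by $\|V\|_\infty$. Call the line $\R\delta$ \emph{active} if $q_\delta$ is not constant. Join two active lines by an edge if they are not orthogonal. Our hypothesis is:

\smallskip\noindent{\bf (ND)} \emph{Every connected component of the graph of active lines is infinite.}

\smallskip\noindent Different components span orthogonal subspaces, so (ND) is the hypothesis stated in the Introduction.

\begin{lemma}\label{wells}
Let $V=\sum_{\gamma\in\Lambda}W(\cdot-\gamma)$, where $W\neq0$ has compact support and the translates of its support are disjoint. Then $V$ satisfies {\rm(ND)}.
\end{lemma}

\begin{proof}
If a component is finite, $\hV$ is supported in finitely many hyperplanes through $0$. Then a product of directional derivatives annihilates $V$, and therefore $W$. Since the Fourier transform of $W$ is entire, $W=0$.
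\end{proof}

\section{Main results}\label{results}

\begin{theorem}[Rigidity of centrosymmetric potentials]\label{main}
Let $d\ge2$. Let $V,\tV$ be real, bounded, even and $\Lambda$-periodic, and let $V$ satisfy {\rm(ND)}. Suppose that $E_b(k)=\widetilde E_b(k)$ for all $b$ and all $k\in\R^d$, or only that $B(V)=B(\tV)$. Then
\[
\tV(x)=V(x+a)
\]
for some $a\in\R^d$ such that $2a$ is a period of $V$.
\end{theorem}

The proof occupies Sections \ref{hill}--\ref{completion}. We first draw the consequences.

\subsection{One piece of one dispersion surface}

We use the theorem of Kn\"orrer and Trubowitz \cite{KT}: for $d=2$ and continuous $V$, any two irreducible components of $B(V)$ differ by a translation of $k$ by an element of $\Gamma$. Liu \cite{Liu} has proved this for all $d$ when $\Lambda=(2\pi\Z)^d$, and the next corollary holds in that setting as well.

\begin{corollary}\label{piece}
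Let $d=2$, let $V,\tV$ be continuous and even, and let $V$ satisfy {\rm(ND)}. Suppose that $\widetilde E_{b'}=c_1E_b+c_0$ on a nonempty open subset of $\R^2$, for some indices $b,b'$ and real constants $c_1>0$, $c_0$. Then $c_1=1$, and $\tV-c_0$ is a translate of $V$ as in Theorem \ref{main}.
\end{corollary}

\begin{proof}
On a smaller open set $E_b$ is real-analytic. The complexification of its graph lies in $B(V)$, and its image under $E\mapsto c_1E+c_0$ lies in $B(\tV)$. By irreducibility this map carries $B(V)$ onto $B(\tV)$.

Choose a real unit vector $\omega$ orthogonal to no nonzero element of $\Gamma$. The diagonal entries $(it\omega+u)^2$ have real part at least $-t^2$, and the distance from the entry $-t^2$ to all the others tends to infinity with $t$. Hence $\min\Re\spec H(it\omega)=-t^2+O(1)$, and likewise for $\tV$. So $c_1=1$, and Theorem \ref{main} applies to $V$ and $\tV-c_0$.
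\end{proof}

A \emph{honeycomb lattice potential} \cite{FW} is smooth, real, periodic under the equilateral triangular lattice, and invariant under inversion and under the rotation $R$ by $120^\circ$ about a center.

\begin{corollary}[Honeycomb potentials]\label{honey}
In Corollary \ref{piece}, let $V,\tV$ be honeycomb lattice potentials centered at $0$. Then $\tV=V+c_0$.

In particular, for the arrays of nonzero disjoint wells of \cite{FLW} and for every $\lambda>0$, the function $\lambda^2V_0$ is determined by any open piece of any dispersion surface, known up to a shift and a positive rescaling of the energy.
\end{corollary}

\begin{proof}
Let $u\ne0$ and $\hV(u)\neq0$. The corresponding coefficient of $\tV$ is $e^{ia\cdot u}\hV(u)$, with $e^{ia\cdot u}=\pm1$. By rotation invariance this sign is the same for $u$, $Ru$ and $R^2u$. These vectors add up to $0$, so the cube of the sign is $1$, and the sign is $+1$. Arrays of wells satisfy (ND) by Lemma \ref{wells}. They vanish at the centers of the hexagons, so $c_0=0$.
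\end{proof}

\subsection{The periodic spectrum}

A lattice has \emph{simple length spectrum} if $|\gamma|=|\gamma'|$ implies $\gamma'=\pm\gamma$ for lattice vectors. For such $\Lambda$, two real-analytic potentials with the same eigenvalues at $k=0$ have the same eigenvalues at every real $k$ (\cite{ERT}; see \cite[Theorem 5.44]{Ku}). Theorem \ref{main} therefore gives:

\begin{corollary}\label{periodic}
Let $\Lambda$ have simple length spectrum, let $V,\tV$ be even and real-analytic, and let $V$ satisfy {\rm(ND)}. If $-\Delta+V$ and $-\Delta+\tV$ have the same eigenvalues on $\R^d/\Lambda$, with multiplicities, then $\tV$ is a translate of $V$.
\end{corollary}

\section{Hill's equation at complex quasi-momentum}\label{hill}

Let $q=q_\delta$ have mean zero, and let $p=2\pi/|\delta|$ be its period. Define on $\ell^2(\Z)$
\[
T(\kappa)_{jj'}=(\kappa+j|\delta|)^2\delta_{jj'}+\hV\big((j-j')\delta\big).
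\]
For the equation $-y''+qy=zy$, let $\Delta(z)$ be half the trace of the monodromy matrix. Let $\Theta(z)=y(p)$, where $y(0)=0$ and $y'(0)=1$. We recall three standard facts \cite{Ea,MO,KK}.

\smallskip\noindent{\bf (H1)} The eigenvalues of $T(\kappa)$ are the roots of $\Delta(z)=\cos\kappa p$, and simple roots are algebraically simple eigenvalues. The gaps, open or closed, are numbered $l=1,2,\dots$, and the ends of gap $l$ are within $\|q\|_\infty$ of $(l|\delta|/2)^2$. An eigenspace has dimension two only if $\kappa\in\frac12|\delta|\Z$ and the eigenvalue is a closed gap. The zeros $\mu_1<\mu_2<\cdots$ of $\Theta$ are simple, and $\Theta>0$ below $\mu_1$. Because $q$ is even, $\mu_l$ is an end of gap $l$.

\smallskip\noindent{\bf (H2)} There are heights $h_l\ge0$, positive exactly when gap $l$ is open, with the following property. Let $\mathcal K$ be the upper half-plane slit along the segments from $\pm l|\delta|/2$ to $\pm l|\delta|/2+ih_l$. There is a conformal map $Z$ of $\mathcal K$ onto $\C\setminus[\inf\spec,\infty)$ such that
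\[
\Delta(Z(\kappa))=\cos\kappa p,\qquad Z(-\bar\kappa)=\overline{Z(\kappa)},
\]
and $Z(\kappa)-\kappa^2\to0$ as $\Im\kappa\to\infty$ with $\Re\kappa$ bounded. It maps the points of positive height on either side of the $l$-th slits into the interior of gap $l$. The heights and $Z$ depend only on $\Delta$.

\smallskip\noindent{\bf (H3)} Give $h_l$ the sign $+$ or $-$ according as $\mu_l$ is the upper or lower end of gap $l$. The sequence of signed heights defines a bijection from real even mean-zero $L^2$ potentials of period $p$ onto real sequences with $\sum l^2h_l^2<\infty$.

\smallskip
In particular $q\ne0$ if and only if some gap is open.

\begin{lemma}[Translations]\label{transl}
Let $g$ be the greatest common divisor of the indices of the open gaps of $q\neq0$, and let $t\in\frac p{2g}\Z$. Then $q$ has period $p/g$, and $q(\cdot+t)$ is even. Its signed heights are those of $q$ multiplied by $e^{il|\delta|t}$.
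\end{lemma}

\begin{proof}
By (H3) there is an even potential of period $p/g$ whose $j$-th signed height is the $(gj)$-th signed height of $q$. Regarded as $p$-periodic it has the same signed heights as $q$, so it equals $q$.

If gap $l$ is open, the Floquet solution $y$ at $\mu_l$ is unique up to a factor. It is odd and satisfies $y(x+p/g)=(-1)^{l/g}y(x)$. Hence $y(t-x)=-e^{il|\delta|t}y(t+x)$. So $y(t)=0$, that is, $\mu_l$ is a Dirichlet eigenvalue of $q(\cdot+t)$, exactly when $e^{il|\delta|t}=1$.
\end{proof}

Differentiation of $\Delta(Z)=\cos\kappa p$ shows that $\Delta'(Z)\ne0$ wherever $Z$ is holomorphic and $\Im\kappa>0$. So $Z(\kappa)$ is an algebraically simple eigenvalue. Since $T^T=T$ and $\mathcal K$ is simply connected, there is a holomorphic eigenvector $\phi(\kappa)$ on $\mathcal K$ with $\phi^T\phi=1$. The eigenvalue equation reads
\[
\phi_j=\frac{(\hV\phi)_j}{Z-(\kappa+j|\delta|)^2}\qquad(j\ne0),
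\]
and the denominator has modulus at least $|j||\delta|\Im\kappa$ for large $\Im\kappa$. So, with the right choice of sign, $\phi\to\one_0$ in $\ell^1$ as $\Im\kappa\to\infty$ with $\Re\kappa$ bounded.

\begin{lemma}[The sign of a gap is a monodromy]\label{mono}
Let gap $l$ be open. Continue $Z$ and $\phi$ from right to left across the slit $\Re\kappa=-l|\delta|/2$, at a height in $(0,h_l)$. The continuations are
\[
Z(\kappa+l|\delta|)\qquad\text{and}\qquad \tau\,\big(\phi_{j-l}(\kappa+l|\delta|)\big)_{j\in\Z},\quad\tau=\pm1 .
\]
If $\tilde q$ is even and has the same discriminant as $q$, then $\tau\tilde\tau=+1$ if $\mu_l=\tilde\mu_l$, and $\tau\tilde\tau=-1$ otherwise.
\end{lemma}

\begin{proof}
On the slit $\kappa+l|\delta|=-\bar\kappa$, and $Z$ is real. So $Z(\kappa)$ on the right and $Z(\kappa+l|\delta|)$ on the left have the same boundary values, and they glue holomorphically. The eigenvalue is simple, so the normalized eigenvectors glue up to a sign $\tau$.

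Put $\Phi=\sum_j\phi_j$. The Green's function of Hill's operator with quasi-momentum $\kappa$ has the value $\Theta(z)/(2\Delta(z)-2\cos\kappa p)$ at $(0,0)$. Near $z=Z$ its singular part is $\Phi^2/(p(Z-z))$. Hence
\[
\Phi(\kappa)^2=-\frac{p\,\Theta(Z)}{2\Delta'(Z)} .
\]
Since also $\Phi\to1$ as $\Im\kappa\to\infty$, we get $\Phi(-\bar\kappa)=\overline{\Phi(\kappa)}$. At the crossing point the gluing therefore gives $\Phi=\tau\bar\Phi$, so $\tau$ is the sign of the nonzero real number $\Phi^2$. Thus $\tau\tilde\tau$ is the sign of $\Theta\widetilde\Theta$ inside gap $l$. By (H1) this is positive exactly when $\mu_l=\tilde\mu_l$.
\end{proof}

\section{Two-level reductions and exceptional points}\label{twolevel}

From now on we assume that $B(V)=B(\tV)$; see Lemma \ref{realcomplex}.

\subsection{Limits in which at most two lattice lines are resonant}

Let $A_\nu=D_\nu+\hV$ on $\ell^2(\Gamma)$, with $D_\nu$ diagonal. Let $I=I_1\sqcup I_2$, where $I_1=\Z$ and $I_2$ is $\Z$, $\{0\}$ or empty. Define $x_\nu:I\to\Gamma$ by $x_\nu(j)=j\delta$ on $I_1$ and $x_\nu(j)=m_\nu+j\delta'$ on $I_2$. Here $\delta,\delta'$ are fixed and $|m_\nu|\to\infty$. Put $\iota_\nu\one_j=\one_{x_\nu(j)}$.

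\begin{lemma}\label{limit}
Suppose that
\begin{enumerate}
\item[(i)] $D_\nu(x_\nu(j))\to d_j$ for each $j$, and $|d_j|\to\infty$ as $|j|\to\infty$;
\item[(ii)] whenever $D_\nu(u_\nu)$ is bounded along a subsequence, $u_\nu=x_\nu(j)$ along a further subsequence, with $j$ fixed.
\end{enumerate}
Let $A_\infty$ be $\operatorname{diag}(d_j)$ plus the direct sum of the restrictions of $\hV$ to the two parts of $I$. Then, locally uniformly for $z\notin\spec A_\infty$,
\[
\big\|(A_\nu-z)^{-1}-\iota_\nu(A_\infty-z)^{-1}\iota_\nu^T\big\|\to0 .
\]
\end{lemma}

\begin{proof}
Fix $z_0\notin\{d_j\}$ and put $K=\operatorname{diag}(d_j-z_0)^{-1/2}$, which is compact. By (i) and (ii),
\[
R_\nu:=(D_\nu-z_0)^{-1}=\iota_\nu K^2\iota_\nu^T+o(1)
\]
in norm. Let $W=\hV+z_0-z$. The operators $\iota_\nu^TW\iota_\nu$ are uniformly bounded. They converge weakly to $W_\infty=A_\infty-\operatorname{diag}(d_j)+z_0-z$, because $\hV(u)\to0$ at infinity. So $K\iota_\nu^TW\iota_\nu K\to KW_\infty K$ in norm, and $I+KW_\infty K$ is invertible. It follows that $I+R_\nu W$ has a uniformly bounded inverse for large $\nu$, and
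\[
(A_\nu-z)^{-1}=(I+R_\nu W)^{-1}R_\nu=\iota_\nu K(I+KW_\infty K)^{-1}K\iota_\nu^T+o(1).\qedhere
\]
\end{proof}

Integration over a circle avoiding $\spec A_\infty$ gives, for the Riesz projections,
\begin{equation}\label{riesz}
P_\nu=\iota_\nu P_\infty\iota_\nu^T+o(1),\qquad A_\nu P_\nu=\iota_\nu A_\infty P_\infty\iota_\nu^T+o(1).
\end{equation}
In particular the ranks are eventually equal. For families depending on a parameter in a compact set, these limits are uniform if (i) and (ii) hold along all convergent sequences of parameters.

As a first application we recover a result of \cite{ERT}. Take $k=\kappa\hd+i\nu\beta$ with $\kappa$ real, $\beta\perp\delta$, and $\beta\cdot u\ne0$ for all $u\in\Gamma\setminus\R\delta$. Then Lemma \ref{limit} applies to $H(k)-k^2+\kappa^2$, with $A_\infty=T(\kappa)$. So $T(\kappa)$ and $\widetilde T(\kappa)$ have the same spectrum. Choosing $\cos\kappa p=0$, we see that $\Delta$ and $\widetilde\Delta$ have the same zeros. These are simple and determine the discriminant, so $\Delta=\widetilde\Delta$. In particular the means of $V$ and $\tV$ agree, and we take them to be $0$.

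\begin{definition}
Let $\cO\subset\Gamma$ be the set of vectors $n=\pm l\delta$ such that gap $l$ of $q_\delta$ is open. For such $n$ put $\eps(n)=+1$ if $\mu_l=\tilde\mu_l$, and $\eps(n)=-1$ otherwise.
\end{definition}

The lines spanned by the elements of $\cO$ are exactly the active lines.

\subsection{Charts and their signs}

\begin{definition}
A \emph{chart} for $V$ consists of:
\begin{enumerate}
\item holomorphic coordinates $(s,\xi)\in\Sigma\times\{|\xi|<r\}$ on an open set of $k\in\C^d$, with $\Sigma$ connected;
\item a continuous family of discs, each containing exactly two eigenvalues of $H(k)$, counted with algebraic multiplicity;
\item a holomorphic basis $\varphi_1,\varphi_2$ of the corresponding spectral subspace, with $\varphi_a^T\varphi_b=\delta_{ab}$, in which the matrix $h$ of $H(k)$ satisfies
\[
|h_{22}-h_{11}-\xi|+2|h_{12}|\le r/2 .
\]
\end{enumerate}
\end{definition}

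By \eqref{sym}, $h$ is symmetric. Its discriminant is therefore $f_+f_-$, where
\[
f_\pm=h_{22}-h_{11}\mp2ih_{12}.
\]
By Rouch\'e's theorem each $f_\pm(s,\cdot)$ has exactly one zero $\xi_\pm(s)$, and it is holomorphic in $s$. Where both functions vanish, $h$ is scalar and the eigenspace has dimension two; we call such $k$ a \emph{diabolic point}. Where only $f_\pm$ vanishes, the double eigenvalue has a one-dimensional eigenspace, spanned by $\varphi_1\pm i\varphi_2$; we call such $k$ an \emph{exceptional point}.

Call the chart \emph{split} if $\xi_+\not\equiv\xi_-$. A split chart has exceptional points over every open subset of $\Sigma$, and its diabolic points form a set of dimension at most $d-2$. A chart that is not split has a hypersurface of diabolic points and no exceptional points.

\begin{lemma}\label{sign}
Suppose that the same coordinates and discs give charts for $V$ and $\tV$. Then both are split or neither is. If they are split, they have the same exceptional points, and there is a constant $\eta=\pm1$ such that at each of them the eigenvectors are
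\[
\psi=\varphi_1+i\varsigma\varphi_2,\qquad\tilde\psi=\tilde\varphi_1+i\varsigma\eta\,\tilde\varphi_2\qquad(\varsigma=\pm1).
\]
\end{lemma}

\begin{proof}
The set of $k$ for which the disc contains only one distinct eigenvalue is determined by the Bloch variety. So $\{\xi_+(s),\xi_-(s)\}=\{\tilde\xi_+(s),\tilde\xi_-(s)\}$ for all $s$. Since $\Sigma$ is connected and the functions are holomorphic, either $\tilde\xi_\pm\equiv\xi_\pm$ or $\tilde\xi_\pm\equiv\xi_\mp$.
\end{proof}

We shall construct all bases in the same way. If $P$ is the Riesz projection and $b_1,b_2$ approximate the desired basis, set
\begin{equation}\label{basis}
F=(Pb_1,Pb_2),\qquad(\varphi_1,\varphi_2)=F\,(F^TF)^{-1/2},
\end{equation}
using the square root near the identity.

\section{Charts along Bragg hyperplanes}\label{bragg}

Put $v=\max(1,\|V\|_\infty,\|\tV\|_\infty)$, $r=C_0v$ and $L=C_0r$, where $C_0$ is a large absolute constant. For $m\in\Gamma\setminus\{0\}$ use the coordinates
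\[
k=-\frac m2+s+\frac{\xi\,m}{2|m|^2},\qquad s\in\C^d,\quad s\cdot m=0 .
\]
The diagonal entries of $A=H(k)-k^2$ are
\begin{equation}\label{D}
D(u)=u\cdot(u-m)+2s\cdot u+\xi\,\frac{u\cdot m}{|m|^2}.
\end{equation}
Thus $D(0)=0$ and $D(m)=\xi$. Let $G_m$ be the open set of $s$ such that $|D(u)|>L$ for all $u\ne0,m$ and all $|\xi|\le r$.

\begin{lemma}\label{braggchart}
Each connected component of $G_m$ carries charts for $V$ and $\tV$, with discs $|z-k^2|<L/2$. Their basis vectors are within $1/100$ of $\one_0$ and $\one_m$.
\end{lemma}

\begin{proof}
On $|z|=L/2$ we have $\|(D-z)^{-1}\|\le3/L$, so $\|(A-z)^{-1}-(D-z)^{-1}\|\le Cv/L^2$. If $P_0$ projects onto $\one_0,\one_m$, then $\|P-P_0\|\le Cv/L$ and $\|AP-DP_0\|\le Cv$. Apply \eqref{basis} to $\one_0,\one_m$. The matrix of $A$ is $\operatorname{diag}(0,\xi)+O(v)$, with an absolute constant.
\end{proof}

If these charts are split, their sign $\eta$ can be read at any exceptional point:
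\begin{equation}\label{chi}
\Big|\frac{\tilde\psi(m)/\tilde\psi(0)}{\psi(m)/\psi(0)}-\eta\Big|<\frac12 .
\end{equation}

\subsection{The principal components}

Let $A_0$ and then $M_0$ be large constants, depending on $\Gamma$ and $L$. Call a lattice plane $\Pi$ \emph{dense} if $\Gamma\cap\Pi$ has covolume at most $A_0$. There are finitely many dense planes. Call $m$ \emph{admissible} if $|m|\ge M_0$ and $m$ lies in at most one dense plane. Apart from a bounded set, this excludes only finitely many lines through $0$.

Let $m$ be admissible. If $u\in\Gamma\cap\R m$ and $u\neq0,m$, then $|D(u)|>L$, because $|u||u-m|\ge c\max(|u|,|m|)$. Call a real vector $\beta\perp m$ \emph{regular} if $\beta\cdot u\ne0$ for all $u\in\Gamma\setminus\R m$. When $\Re s$ stays bounded, only finitely many $u$ can have $|\Re D(u)|\le L$. So for regular $\beta$ and any compact convex set $X$ of values of $s$, the sets $X+it\beta$ lie in $G_m$ for all large $t$. They lie in a single component $G(\beta)$, which does not depend on $X$. We call the components $G(\beta)$ \emph{principal}.

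\begin{lemma}\label{principal}
Any two principal components of $G_m$ are equal or complex conjugate.
\end{lemma}

\begin{proof}
Let $U$ be the finite set of $u\in\Gamma\setminus\R m$ for which $|\Re D(u)|\le L$ for some $|\Re s|\le|m|$ and $|\xi|\le r$. For $u\in U$, the plane $\Pi=\spn(m,u)$ defines a wall $\Pi^\perp$ in $m^\perp$. Distinct planes define distinct walls. If regular $\beta,\beta'$ lie in one chamber, the segment $it[\beta,\beta']$ lies in $G_m$ for large $t$, so $G(\beta)=G(\beta')$.

We claim that the wall of a plane $\Pi$ which is not dense can be crossed. Let $\omega\in\Pi$ be a unit vector orthogonal to $m$. It suffices to find $y\in[0,|m|]$ such that $|\Re D(u)|>L$ for all $u\in\Gamma\cap\Pi\setminus\R m$ and $|\xi|\le r$ when $\Re s=y\omega$. For then $y\omega+it[\beta,\beta']\subset G_m$ for large $t$, whenever $[\beta,\beta']$ meets only this wall.

Write $u_1=u\cdot m/|m|$, $u_2=u\cdot\omega$ and $\varrho=\min(|u|,|u-m|)$. If $u$ rules out a value $y$, then $|u|\le4|m|$ and
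\begin{equation}\label{bad}
\big|u_1(u_1-|m|)+u_2^2+2yu_2\big|\le2L .
\end{equation}
If $|u_2|<\varrho/32$, then $|u_1(u_1-|m|)|\ge\varrho(\varrho+|m|)/8$, and the left side of \eqref{bad} is at least $\varrho|m|/16>2L$. Hence $|u_2|\ge\varrho/32$, and $u$ rules out an interval of length at most $64L/\varrho$. A disc of radius $X$ about $0$ contains at most $C(X+X^2/A_0)$ nonzero points of $\Gamma\cap\Pi$, with $C=C(\Gamma)$. So the total length ruled out is at most $CL(\log|m|+|m|/A_0)$. This is less than $|m|$ for large $A_0$ and $M_0$, which proves the claim.

At most one wall comes from a dense plane, and $G(\beta)$ is constant on each side of it. The map $\beta\mapsto-\beta$ exchanges the sides, and $G(-\beta)=\overline{G(\beta)}$.
\end{proof}

By \eqref{sym}, complex conjugation preserves exceptional points and conjugates the ratio in \eqref{chi}. So the following does not depend on the choice of principal component.

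\begin{definition}
Let $\cS$ be the set of admissible $m$ whose principal charts are split. For $m\in\cS$ let $\eta(m)$ be their sign.
\end{definition}

\begin{lemma}\label{OinS}
Every admissible $m\in\cO$ belongs to $\cS$.
\end{lemma}

\begin{proof}
Let $m=l\delta$ with $l\ge1$, and suppose $m\notin\cS$. Take $s=i\nu\beta$ with $\beta$ regular, and $\xi=\xi_+(s)$. Along a subsequence $\xi\to\xi_0$ with $|\xi_0|\le r$. Lemma \ref{limit} applies with $A_\infty=T(\kappa)-\kappa^2$ and $\kappa=-|m|/2+\xi_0/(2|m|)$. Our points are diabolic, so by \eqref{riesz}, $T(\kappa)$ has a two-dimensional eigenspace, with eigenvalue within $L/2$ of $\kappa^2$. As $M_0$ is large, (H1) forces $\xi_0=0$ and shows that gap $l$ is closed. This contradicts $m\in\cO$.
\end{proof}

The next lemma recognizes points of a principal component.

\begin{lemma}\label{access}
For every $C$ there is $K$ with the following property. Let $m$ be admissible, $|m|\ge K$, and let $\Pi$ be a lattice plane containing $m$. Let $\omega\in\Pi$ be a unit vector orthogonal to $m$, and let $\beta\in\Pi^\perp$ satisfy $\beta\cdot u\ne0$ for all $u\in\Gamma\setminus\Pi$. If $T$ is large enough, depending on these data, then all points
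\[
s=y\omega+s_\perp,\qquad|\Re y|\le C|m|,\quad K\le|\Im y|\le|m|,
\]
with $s_\perp\in\Pi^\perp\otimes\C$ and $|s_\perp-iT\beta|\le1$, lie in principal components. (For $d=2$, $\beta=s_\perp=0$.)
\end{lemma}

\begin{proof}
Choose a small $\epsilon$ with the sign of $\Im y$ such that $\beta+\epsilon\omega$ is regular. We show that the ray $s+it(\beta+\epsilon\omega)$, $t\ge0$, lies in $G_m$. The real part of $s$ is constant on it, so only finitely many $u$ matter, independently of $T$. For those outside $\Pi$, $|\Im D(u)|>L$ if $T$ is large and $\epsilon$ small.

Let $u\in\Pi$ and $|D(u)|\le L$. In the notation of \eqref{bad}, the real part of \eqref{D} gives $|u|\le C_1|m|$. The imaginary part then gives $|u_2|\le C_2/K$. The real part now gives $|u_1(u_1-|m|)|\le C_3(1+|m|/K)$. So $u$ is within $C_4/K$ of $0$ or $m$. The $C_j$ do not depend on $K$, so $u\in\{0,m\}$ when $K$ is large.
\end{proof}

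\section{Passage through a gap}\label{passage}

We say that a sequence $m_\nu\in\Gamma$ \emph{escapes along} a unit vector $e$ if $|m_\nu|\to\infty$, $m_\nu/|m_\nu|\to e$ and $m_\nu\notin\R e$ for large $\nu$. Such a sequence meets each line through $0$ only finitely often, so it is eventually admissible. Let $\sigma u=u-2(u\cdot e)e$. In an oriented plane, $u\wedge u'$ denotes the determinant.

\begin{proposition}\label{step}
Let $n\in\cO$ be oblique to $e$, and let $m_\nu$ and $m_\nu-n$ escape along $e$. Put $\Pi_\nu=\spn(m_\nu,n)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\dist(m_\nu,\R e)\to\infty$, or the planes $\Pi_\nu$ are pairwise distinct;
\item[(b)] $\Pi_\nu$ is a fixed plane, $e\wedge m_\nu\to c\in\R$, and
\[
n':=\Big(1-\frac{2c}{e\wedge n}\Big)\sigma n\ \notin\ \cO .
\]
\end{enumerate}
Then for all large $\nu$,
\[
m_\nu\in\cS\quad\Longrightarrow\quad m_\nu-n\in\cS\ \text{ and }\ \eta(m_\nu-n)=\eta(m_\nu)\,\eps(n).
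\]
\end{proposition}

\begin{proof}
We often drop the index $\nu$. Write $n=l\delta$ with $\delta$ primitive and $l\ge1$.

\smallskip\noindent\emph{Step 1: a path through the gap.}
Say that there is a \emph{second line} if (b) holds and $\sigma\hd=\hat\delta'$ for a primitive $\delta'\in\Gamma$. In that case put $b=c/(e\wedge\hd)$, and let $T_2,Z_2,\phi^{(2)}$ be the objects of Section \ref{hill} for $q_{\delta'}$. Otherwise put $b=0$, let $T_2(\kappa)=Z_2(\kappa)=\kappa^2$ act on $\C$, and let $\phi^{(2)}=\one_0$.

Since $n'=(|n|-2b)\sigma\hd\notin\cO$, the slit domain of a second line has no slit at $\Re\kappa=-|n|/2+b$. So for small $\vartheta>0$, $Z_2(\kappa+b)$ and $\phi^{(2)}(\kappa+b)$ are holomorphic on
\[
|\Re\kappa+|n|/2|<2\vartheta,\qquad\Im\kappa>0 .
\]
We also take $\vartheta<|\delta|/4$.

Let $Y$ be a large constant. Consider the arc that starts at $-|n|/2+\vartheta+iY$, descends to height $h_l/2$, moves left by $2\vartheta$, and ascends to $-|n|/2-\vartheta+iY$. Let $\Sigma_0$ be a thin simply connected neighborhood of it. Continue the eigenvalue and eigenvector of $T_1=T$, the operator for $q_\delta$, along the arc, and call them $Z_1,\phi^{(1)}$. By Lemma \ref{mono}, up to errors which tend to $0$ as $Y\to\infty$,
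\begin{equation}\label{ends}
\begin{aligned}
&Z_1\approx\kappa^2,&&\phi^{(1)}\approx\one_0&&\text{near the start,}\\
&Z_1\approx(\kappa+|n|)^2,&&\phi^{(1)}\approx\tau\one_l&&\text{near the end.}
\end{aligned}
\end{equation}
Near both ends $Z_2(\kappa+b)\approx(\kappa+b)^2$ and $\phi^{(2)}\approx\one_0$. The functions $Z_1,Z_2$ are the same for $\tV$, and $\tau\tilde\tau=\eps(n)$.

\smallskip\noindent\emph{Step 2: coordinates.}
Write $m=m_1\hd+m_2\omega$, where $\omega\in\Pi_\nu$ is a unit vector orthogonal to $\delta$ and $m_2>0$. Since $n$ is not parallel to $e$, $m_2\ge c_0|m|$ for some $c_0>0$. For $\kappa\in\Sigma_0$ and small $\xi$ put
\[
\zeta=Z_1(\kappa)-Z_2(\kappa+b)+(\kappa+b)^2+\xi,\qquad k=\kappa\hd+k_2\omega+k_\perp,
\]
where
\begin{equation}\label{k2}
k_2=-\frac{m_2}2+\frac{\zeta-(\kappa+m_1)^2}{2m_2}=-\frac{|m|^2}{2m_2}+O(1).
\end{equation}
Here $k_\perp$ ranges over the unit ball about $iT_\nu\beta_\nu$ in $\Pi_\nu^\perp\otimes\C$, with $\beta_\nu$ as in Lemma \ref{access}. Then $(\kappa,k_\perp,\xi)$ are holomorphic coordinates.

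The diagonal entries of $A_\nu=H(k)-k^2+\kappa^2$ are $D(u)=(k+u)^2-k^2+\kappa^2$. They satisfy
\[
D(j\delta)=(\kappa+j|\delta|)^2,\qquad D(m)=\zeta .
\]
Choose $T_\nu$ so large that $|D(u)|\ge\nu$ for all $u\notin\Pi_\nu$, and that Lemma \ref{access} applies to $m$ and $m-n$. The first requirement can be met because $\Re D(u)$ does not depend on $T_\nu$ and tends to infinity with $u$.

\smallskip\noindent\emph{Step 3: the resonant lattice points.}
Suppose $D(u)$ stays bounded along a subsequence. Then $u\in\Pi_\nu$, say $u=tm+y\hd$, and a direct computation gives
\[
D(u)=t(t-1)|m|^2+2tym_1+(\kappa+y)^2+t(\zeta-\kappa^2).
\]
As $D(u)=|u|^2+O(|m||u|)+O(1)$, $t$ is bounded. The imaginary part shows that $y$ is bounded, since $\Im\kappa$ is bounded below on $\Sigma_0$. Then $t(t-1)=O(1/|m|)$. So along a further subsequence either $u$ or $w=u-m$ is constant.

If $u$ is constant, then $D(u)=2k_2\,u\cdot\omega+O(1)$ forces $u\in\Z\delta$.

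Suppose $w\neq0$ is constant. We have $D(m+w)=\zeta+2(k+m)\cdot w+w^2$. Let $\sigma_m$ be the reflection in $m^\perp$, so that $\sigma_m\to\sigma$. From $2k\cdot m+m^2=\zeta-\kappa^2$ we get $k+m=\sigma_mk+O(1/|m|)$. Hence
\[
(k+m)\cdot w=\kappa\,\hd\cdot\sigma_mw+k_2\,\omega\cdot\sigma_mw+o(1).
\]
Boundedness forces $\omega\cdot\sigma_mw\to0$, so $w=x\,\sigma\hd$ with $x$ real. Because $n$ is oblique to $e$, $w$ is not parallel to $n$. So $\Pi_\nu=\spn(n,w)$ is constant along the subsequence and contains $e$. Orient it by $(\hd,\omega)$, and let $\theta$ be the angle from $e$ to $m$. On this plane $\sigma_m\sigma$ is the rotation by $2\theta$. Therefore
\[
(k+m)\cdot w=x(\kappa\cos2\theta+k_2\sin2\theta)+o(1),
\]
and by \eqref{k2},
\[
k_2\sin2\theta=(1+o(1))\frac{e\wedge m}{e\wedge\hd}.
\]
Under (a), either the constancy of the plane or the boundedness of this quantity is impossible. Under (b) there is a second line, and the same formulas give, for each $j$,
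\[
D(m+j\delta')\to\zeta-(\kappa+b)^2+(\kappa+b+j|\delta'|)^2 .
\]
So in all cases Lemma \ref{limit} applies, uniformly in the parameters, with
\[
A_\infty=T_1(\kappa)\oplus\big(T_2(\kappa+b)+\zeta-(\kappa+b)^2\big).
\]

\smallskip\noindent\emph{Step 4: a chart along the path.}
The two summands have simple eigenvalues $Z_1$ and $Z_1+\xi$. By compactness there is $r_1\in(0,1/4)$ such that, for $\kappa\in\overline{\Sigma_0}$ and $|\xi|\le r_1$, the rest of $\spec A_\infty$ is at distance more than $3r_1$ from $Z_1$. Use the discs $|z-Z_1|<2r_1$ for $A_\nu$, and apply \eqref{basis} to $\iota_\nu\phi^{(1)}$ and $\iota_\nu\phi^{(2)}$. By \eqref{riesz}, $\varphi_a=\iota_\nu\phi^{(a)}+o(1)$, and the matrix of $A_\nu$ tends to $\operatorname{diag}(Z_1,Z_1+\xi)$. For large $\nu$ we thus obtain charts for $V$ and $\tV$, with the same coordinates and discs. Call them the \emph{path charts}.

\smallskip\noindent\emph{Step 5: the two ends.}
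Let $\kappa$ be near the start of the arc, and express $k$ in the coordinates of Section \ref{bragg} for $m$. The coordinate called $\xi$ there equals $\zeta-\kappa^2$, which has modulus less than $1$ by \eqref{ends}. The two eigenvalues of the path chart are within $1$ of $k^2$.

The coordinate $s$ has the form in Lemma \ref{access}, with $s_\perp=k_\perp$. By \eqref{k2}, $|\Re y|\le C|m|$, with $C$ depending only on $c_0$. Also
\[
\Im(\kappa\hd+k_2\omega)=\Im\kappa\,\Big(\hd-\frac{m_1}{m_2}\omega\Big)+o(1).
\]
The main term is orthogonal to $m$ and has length at least $\Im\kappa$. So $|\Im y|$ is bounded, and exceeds $K$ if $Y$ was chosen large. Hence this part of the path chart lies in a principal chart of $m$.

Near the end of the arc the same argument places $k+n$ in a principal chart of $m-n$. Indeed, $H(k+n)$ is $H(k)$ with indices shifted by $n$, and $(k+m)^2-(k+n)^2=\zeta-(\kappa+|n|)^2$ is small by \eqref{ends}.

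Now let $m\in\cS$. If the path charts were not split, they would put a hypersurface of diabolic points into a principal chart of $m$, which is impossible. So they are split, with some sign $\eta_*$, and they have exceptional points near both ends. Those near the end show that $m-n\in\cS$.

Near the start, $\varphi_1,\tilde\varphi_1\approx\one_0$ and $\varphi_2,\tilde\varphi_2\approx\one_m$. So Lemma \ref{sign} and \eqref{chi} give $\eta(m)=\eta_*$. Near the end, $\varphi_1\approx\tau\one_n$, $\tilde\varphi_1\approx\tilde\tau\one_n$ and $\varphi_2,\tilde\varphi_2\approx\one_m$. Hence
\[
\frac{\tilde\psi(m)/\tilde\psi(n)}{\psi(m)/\psi(n)}\approx\eta_*\tau\tilde\tau,
\]
and \eqref{chi} gives $\eta(m-n)=\eta_*\eps(n)$.
\end{proof}

\section{Closed polygons; completion of the proof of Theorem \ref{main}}\label{completion}

Fix a component of the graph of active lines, and let $\cO_0$ be the part of $\cO$ lying on its lines. Call a unit vector $e$ \emph{free} if some sequence $m_\nu\in\cS$ escapes along $e$ with $\dist(m_\nu,\R e)\to\infty$. The next lemma is the only place where (ND) is used.

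\begin{lemma}\label{free1}
There is a free vector oblique to some element of $\cO_0$.
\end{lemma}

\begin{proof}
By (ND) there are pairwise non-parallel $m_\nu\in\cO_0$. After passing to a subsequence they escape along some $e$, and by Lemma \ref{OinS} they lie in $\cS$. Fix $n\in\cO_0$ oblique to $e$; a late term of the sequence will do. We show that $e$ is free. Passing to a subsequence, we may assume that the planes $\spn(m_\nu,n)$ are pairwise distinct or all equal.

\emph{Distinct planes.} After changing the sign of $n$ if necessary and passing to a subsequence, we have
\begin{equation}\label{away}
m_\nu^\perp\cdot n^\perp\le0,
\end{equation}
where $\perp$ denotes the component orthogonal to $e$. Repeated use of Proposition \ref{step}(a) gives $m_\nu-jn\in\cS$ for each $j\ge0$ and all $\nu\ge\nu(j)$. This vector is at distance at least $j|n^\perp|$ from $\R e$. A diagonal sequence shows that $e$ is free.

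\emph{One plane $\Pi$.} Consider the $\sigma$-invariant cones
\[
\mathcal N_\theta=\{u\in\Pi:|e\wedge u|\le\theta|e\cdot u|\},\qquad\theta>0 .
\]
If $e\wedge u$ is unbounded on $\cO\cap\mathcal N_\theta$ for every $\theta$, then $e$ is free by Lemma \ref{OinS}. Otherwise fix $\theta$ such that
\[
B=\sup\{|e\wedge u|:u\in\cO\cap\mathcal N_\theta\}<\infty .
\]
Then $B>0$, and we may assume that $e\wedge m_\nu\to c\in\R$.

Suppose $c=0$. Then $\R e\cap\Gamma=\{0\}$, since otherwise the values of $e\wedge u$ on $\Gamma\cap\Pi$ would be discrete, while $m_\nu\notin\R e$. Take $n_1\in\cO\cap\mathcal N_\theta$ with $e\wedge n_1\ne0$. As $n_1-\sigma n_1$ is a nonzero multiple of $e$, we have $\sigma n_1\notin\Gamma$. Proposition \ref{step}(b) lets us replace $m_\nu$ by $m_\nu-n_1\in\cS$. So we may assume that $c\neq0$.

Choose $n_2\in\cO\cap\mathcal N_\theta$ such that $e\wedge n_2$ has the sign opposite to $c$ and $|e\wedge n_2|>B-2|c|$. The vector $n_2'$ of Proposition \ref{step}(b) lies in $\mathcal N_\theta$ and satisfies
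\[
|e\wedge n_2'|=|e\wedge n_2-2c|=|e\wedge n_2|+2|c|>B .
\]
So $n_2'\notin\cO$, and $m_\nu-n_2\in\cS$ for large $\nu$. The new limit $c-e\wedge n_2$ has the sign of $c$ and a larger modulus. The step can therefore be repeated indefinitely with the same $n_2$, and a diagonal sequence shows that $e$ is free.
\end{proof}

\begin{lemma}\label{free2}
For every finite set $F\subset\cO_0$ there is a free vector oblique to all elements of $F$.
\end{lemma}

\begin{proof}
Let $e$ be free, with sequence $m_\nu$, and let $n\in\cO_0$ be oblique to $e$. As before, we may assume \eqref{away}. Let $j_\nu\le\infty$ be maximal such that $m_\nu-jn\in\cS$ for $0\le j\le j_\nu$. If $j_\nu/|m_\nu|\to0$ along a subsequence, Proposition \ref{step}(a) applies to $m_\nu-j_\nu n$ and contradicts maximality. So $j_\nu\ge t_0|m_\nu|$ for large $\nu$, with $t_0>0$.

For $0<t<t_0$ put $e_t=(e-tn)/|e-tn|$. The two sequences $m_\nu-jn$, with
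\[
j=\lfloor t|m_\nu|\rfloor\qquad\text{and}\qquad j=\lfloor t|m_\nu|+|m_\nu|^{1/2}\rfloor,
\]
eventually lie in $\cS$, and their directions tend to $e_t$. Since $n$ is not parallel to $e_t$, at least one of them has unbounded distance from $\R e_t$. So $e_t$ is free.

For all but countably many $t$, $e_t$ is oblique to every $u\in\Gamma$ which is not orthogonal to both $e$ and $n$. Thus each such move keeps the oblique elements of $\cO_0$ and adds all neighbors of $n$ in the graph. Start from Lemma \ref{free1}. Since the component is connected, finitely many moves reach all of $F$.
\end{proof}

\begin{proposition}\label{character}
If $n_1,\dots,n_N\in\cO$ and $n_1+\dots+n_N=0$, then $\eps(n_1)\cdots\eps(n_N)=1$.
\end{proposition}

\begin{proof}
Different components span orthogonal subspaces, so we may assume that all $n_j$ lie in one $\cO_0$. Let $e$ be free and oblique to all of them, with sequence $m_\nu$. Apply Proposition \ref{step}(a) successively to $m_\nu$, $m_\nu-n_1$, $m_\nu-n_1-n_2$, and so on. After $N$ steps we return to $m_\nu$. So for large $\nu$,
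\[
\eta(m_\nu)=\eta(m_\nu)\,\eps(n_1)\cdots\eps(n_N).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{character}, $\eps$ extends to a homomorphism from the lattice generated by $\cO$ to $\{\pm1\}$. Choose $a\in\R^d$ such that this homomorphism is $n\mapsto e^{ia\cdot n}$.

Let $\R\delta$ be active, and let $g$ be as in Lemma \ref{transl}. Then $g\delta$ lies in the lattice generated by $\cO$. So $e^{ig\,a\cdot\delta}=\pm1$, which means that $t=a\cdot\hd\in\frac p{2g}\Z$. By Lemma \ref{transl} and the definition of $\eps$, the even potentials $q_\delta(\cdot+t)$ and $\tilde q_\delta$ have the same signed heights. By (H3) they are equal. If $\R\delta$ is not active, $\tilde q_\delta$ has no open gap, so $\tilde q_\delta=q_\delta=0$.

Hence the Fourier coefficients of $\tV$ are $e^{ia\cdot u}\hV(u)$ for all $u\in\Gamma$, that is, $\tV=V(\cdot+a)$. Finally, Lemma \ref{transl} shows that $\hV$ is supported in the lattice generated by $\cO$. So $2a$ is a period of $V$.
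\end{proof}

\section{Remarks on the hypotheses}\label{remarks}

Some condition like (ND) is necessary. Let $V=V_1(x_1)+V_2(x_2,\dots,x_d)$, where $V_1$ is smooth and even with at least two open gaps. Changing the signs of the heights of $V_1$ gives at least four even potentials with the same dispersion surfaces, and at most two of them are translates of $V$.

We have not decided the case of a finite component with two or more lines, which includes trigonometric polynomials. There Lemma \ref{free1} is not available. If $e$ lies on an active line and $\cO$ is invariant under the reflection $\sigma$, then condition (b) of Proposition \ref{step} fails for sequences on that line.

Evenness of both potentials is used in Lemma \ref{sign}. It makes the discriminant factor into two holomorphic functions, so that the undetermined datum is one sign, constant on each chart. Without it the ambiguity is a meromorphic function on the set of exceptional points, and we do not know how to show that this function is constant.

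Finally, the theorem is a uniqueness statement and gives no stability estimate. By \eqref{wallace}, any such estimate in terms of the rescaled low-lying surfaces must deteriorate in the strong binding regime.

\begin{thebibliography}{99}
\bibitem{Ea} M. S. P. Eastham, \emph{The spectral theory of periodic differential equations}, Scottish Academic Press, 1973.
\bibitem{Es} G. Eskin, Inverse spectral problem for the Schr\"odinger equation with periodic vector potential, \emph{Comm. Math. Phys.} 125 (1989), 263--300.
\bibitem{ER} G. Eskin and J. Ralston, Inverse spectral problems in rectangular domains, arXiv:math/0407213.
\bibitem{ERT} G. Eskin, J. Ralston and E. Trubowitz, On isospectral periodic potentials in $\R^n$, I and II, \emph{Comm. Pure Appl. Math.} 37 (1984), 647--676 and 715--753.
\bibitem{FLW} C. L. Fefferman, J. P. Lee-Thorp and M. I. Weinstein, Honeycomb Schr\"odinger operators in the strong binding regime, \emph{Comm. Pure Appl. Math.} 71 (2018), 1178--1270.
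\bibitem{FW} C. L. Fefferman and M. I. Weinstein, Honeycomb lattice potentials and Dirac points, \emph{J. Amer. Math. Soc.} 25 (2012), 1169--1220.
\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz, There is no two dimensional analogue of Lam\'e's equation, \emph{Math. Ann.} 294 (1992), 295--324.
\bibitem{GT} J. Garnett and E. Trubowitz, Gaps and bands of one dimensional periodic Schr\"odinger operators, \emph{Comment. Math. Helv.} 59 (1984), 258--312.
\bibitem{GH} J. Gj{\o}nnes and R. H{\o}ier, The application of non-systematic many-beam dynamic effects to structure-factor determination, \emph{Acta Cryst.} A27 (1971), 313--316.
\bibitem{GK} C. S. Gordon and T. Kappeler, On isospectral potentials on tori, \emph{Duke Math. J.} 63 (1991), 217--233.
\bibitem{HH} W. D. Heiss and H. L. Harney, The chirality of exceptional points, \emph{Eur. Phys. J. D} 17 (2001), 149--151.
\bibitem{KK} P. Kargaev and E. Korotyaev, The inverse problem for the Hill operator, a direct approach, \emph{Invent. Math.} 129 (1997), 567--593.
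\bibitem{KT} H. Kn\"orrer and E. Trubowitz, A directional compactification of the complex Bloch variety, \emph{Comment. Math. Helv.} 65 (1990), 114--149.
\bibitem{Ku} P. Kuchment, An overview of periodic elliptic operators, \emph{Bull. Amer. Math. Soc.} 53 (2016), 343--414.
\bibitem{Liu} W. Liu, Irreducibility of the Bloch variety for periodic Schr\"odinger operators in arbitrary dimension, arXiv:2609.16763.
\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii, A characterization of the spectrum of Hill's operator, \emph{Math. USSR-Sb.} 26 (1975), 493--554.
\bibitem{Ve} O. Veliev, \emph{Multidimensional periodic Schr\"odinger operator}, Springer, 2015.
\bibitem{Wa} A. Waters, Isospectral periodic torii in dimension 2, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 32 (2015), 1173--1188.
\end{thebibliography}

\end{document}
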